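# Stable blow-up for the complex Navier–Stokes equations, and complex singularities of real flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an open set of complex-valued $H^1$ data whose solutions of the unforced three-dimensional Navier–Stokes equations blow up in finite time. We determine the blow-up profile and the sharp rates. The proof uses no numerical computation. We deduce that almost every real solution has singularities in complex space, and that almost every real datum has a complex multiple that blows up.

## 1. Introduction

We study
$$\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \operatorname{div}u=0\tag{NS}$$
on $\mathbb R^3$ or $\mathbb T^3$, with $u$ taking values in $\mathbb C^3$. All data are divergence free, and $T^*(u_0)$ is the lifespan of the $H^1$ solution.

### Previous results

Li and Sinai [LS] showed that, for an open set of 10-parameter families of complex data with Fourier support near a point $(0,0,k^{(0)})$, some member of each family blows up. Their renormalization argument leads to the recurrence
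$$\Lambda_n=\frac1n\sum_{j=1}^{n-1}f(j/n)\Lambda_j\Lambda_{n-j},\qquad f(\gamma)=6\gamma^2-10\gamma+4.\tag{1.1}$$
Li [L] determined its asymptotics, subject to an initial step checked numerically.

Boldrighini, Frigio and Maponi [BFM] derived from the Li–Sinai asymptotics the rates $(T-t)^{-1}$ for the energy and $(T-t)^{-3}$ for the enstrophy of their "type I" solutions. They observed numerically that the blow-up is confined to isolated points. These works do not give stability under general perturbations, compactly supported data, or a rigorous profile in physical space.

For real solutions, blow-up with smooth forcing was announced in 2026 [O]; see also [LR]. Alpöge and Buckmaster have announced a computer-assisted unforced blow-up from suitably chosen data; see [NGS]. We do not use these results, and we do not prove real blow-up.

A different question about real flows is whether they have singularities at complex points. Real solutions are analytic, so their spectra decay at least exponentially [FT]. Exponential decay was conjectured by von Neumann, and there is strong numerical evidence that complex singularities prevent faster decay [BFPRT]. Upper bounds for the analyticity radius are studied in [BF], and loss of entire analyticity was recently proved for a model equation [CLNZ]. I know of no earlier proof of such a loss for real solutions of (NS).

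### New results

Fix a radial function $m_0$ on $\mathbb R^3$ with $m_0(0)=1$, whose Fourier transform is smooth, nonnegative and supported in $|k|\le1/10$. Write $x=(x_h,x_3)$ and $x^\perp=(-x_2,x_1,0)$. For $\kappa\in\{0,\frac14\}$ let $u_*=b+a$, where
$$b=i\operatorname{curl}\big(m_0(x/R)\,x^\perp\big),\qquad a=ie^{-1/\varepsilon}\operatorname{curl}\big(m_0(\varepsilon x-\kappa e_1)e^{ix_3}x^\perp\big).$$
Thus $b$ is a wide imaginary jet with $b(0)=2ie_3$, and $a$ is a small wave packet.

**Theorem 1 (stable blow-up).** Let $\varepsilon$ be small and $R\ge R_\varepsilon$ large. There is an $H^1(\mathbb R^3;\mathbb C^3)$-neighbourhood $\mathcal O$ of $u_*$ such that every $u_0\in\mathcal O$ has $T=T^*(u_0)<\infty$, and the following hold.

1. There is a finite nonempty set $\Sigma$ of singular points. Outside any neighbourhood of $\Sigma$, $u$ stays bounded as $t\uparrow T$.
2. Near $(x^*,T)$, for $x^*\in\Sigma$, there are analytic functions $\Phi(x_h,t)\in\mathbb C$ and $\mathcal A(x_h,t)\in\mathbb C^3$ such that, with $r=\Phi-ix_3$,
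$$u=\frac{\mathcal A+O(|r|^{1/7})}{r^2},\qquad r(x^*,T)=0,\qquad \operatorname{Re}r\asymp T-t+|x_h-x_h^*|^2 .$$
3. If $\kappa=\frac14$, then $\mathcal A(x_h^*,T)\neq0$ and
$$\|u\|_\infty\asymp(T-t)^{-2},\qquad\|u\|_2^2\asymp(T-t)^{-2},\qquad\|\nabla u\|_2^2\asymp(T-t)^{-4}.$$
4. If $\kappa=0$ and $u_0$ is symmetric under rotation by $\pi$ about the $x_3$-axis, these rates are instead $(T-t)^{-3/2}$, $(T-t)^{-1}$ and $(T-t)^{-3}$.

On $\mathbb T^3$, the conclusions of 1–3 hold on a nonempty open subset of $H^1$.

The set $\mathcal O$ contains $C_c^\infty$ data. Statement 4 gives the rates predicted in [BFM], but the stable rates in statement 3 are faster.

**Theorem 2 (almost every real datum).** Let $\mathbb G$ be any nondegenerate Gaussian measure on the real divergence-free $H^1$ fields on $\mathbb R^3$ or $\mathbb T^3$. For $\mathbb G$-almost every $u_0$:

1. For all $t\in(0,T^*)$ outside a set of Hausdorff dimension zero, $u(\cdot,t)$ is not entire. In particular, $\sup\{\sigma:e^{\sigma|k|}\hat u(t)\in L^2\}$ is finite.
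2. For every $\tau>0$ there is $A\in\mathbb C$ with $T^*(Au_0)\le\tau$.

So the power series in the amplitude, on which [LS] is based, has a finite radius of convergence for almost every datum.

**Theorem 3 (a sharp dissipation-range law).** There are real global solutions on $\mathbb T^3$, with trigonometric-polynomial data, such that for each $t$ in some interval there is $\sigma_*(t)\in(0,\infty)$ with
$$\sum_ke^{2\sigma|k_3|}|\hat u(k,t)|^2\asymp(\sigma_*(t)-\sigma)^{-2}\qquad\text{as }\sigma\uparrow\sigma_*(t).$$

### Method

A variant of (1.1) describes an exact solution of Prandtl's equations that behaves like a double pole along a complex surface (§2). We show that the Navier–Stokes solution is close to this model in a region of complex space far from the pole (§4). We then solve (NS) sideways, with $x_3$ as the evolution variable (§3). The main step proves that the pole is stable under this evolution (§5). The jet carries the pole into real space (§6).

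The singular-manifold viewpoint comes from [WTC]. Its analogue for the complex Burgers equation is studied in [PS]. Our iteration on shrinking domains follows the pattern of KAM theory.

We use the standard local theory [FT, G], which does not depend on the data being real. Solutions are smooth and analytic in $(x,t)$ for $0<t<T^*$. They depend holomorphically on $u_0\in H^1$, with locally uniform analytic bounds, and they continue as long as they stay bounded. Dot products are bilinear.

## 2. The model solution

Set
$$X=\varepsilon x_h,\qquad y=-ix_3-t,\qquad v=-\varepsilon u_h,\qquad w=1+iu_3 .$$
In these variables $\nabla$, $\Delta$ and $\operatorname{div}$ act on $X$, and (NS) becomes
$$\mathcal Lv+\varepsilon^2\nabla p=0,\qquad \mathcal Lw=p_y,\qquad\operatorname{div}v+w_y=0,\tag{2.1}$$
where $\mathcal L=-\partial_t+v\cdot\nabla+w\partial_y+\varepsilon^2\Delta-\partial_y^2$. At $\varepsilon=0$ the pressure decouples, leaving
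$$v_{yy}=-v_t+v\cdot\nabla v+wv_y,\qquad \operatorname{div}v+w_y=0.\tag{2.2}$$
Prandtl's transposition
$$r=y-\varphi(X,t),\qquad\tilde w=w-v\cdot\nabla\varphi\tag{2.3}$$
preserves the form of $v\cdot\nabla+w\partial_y$ and of $\operatorname{div}v+w_y$.

Consider the equation of axisymmetric flow over a stretching surface [W]:
$$G'''=\tfrac12G'^2-GG''.\tag{2.4}$$
The series $G(\zeta)=1+4\sum_{n\ge1}\Lambda_ne^{-n\zeta}$ solves it exactly when
$$(n-1)\Lambda_n=\sum_{j=1}^{n-1}f(j/n)\Lambda_j\Lambda_{n-j}.$$
This is (1.1) with the prefactor $1/n$ replaced by $1/(n-1)$. The symmetrized kernel $6\gamma^2-6\gamma+2$ lies in $[\frac12,2]$. So for $\Lambda_1>0$, the $\Lambda_n$ are bounded above and below by positive geometric sequences. Choose $\Lambda_1>0$ so that the abscissa of convergence is $\operatorname{Re}\zeta=0$.

**Lemma 1.** As $\zeta\downarrow0$, $(\zeta G,\zeta^2G',\zeta^3G'')\to(4,-4,8)$. For some $\eta_0>0$, $G$ continues holomorphically to every $\zeta\notin2\pi i\mathbb Z$ with $\operatorname{Re}\zeta\ge-\eta_0$ and $|\arg(\zeta-2\pi ij)|\le2$ for all $j\in\mathbb Z$.

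*Proof.* Put $K=-G'''$. Differentiating (2.4) gives $K'=-GK$. For real $\zeta>0$ we have $0<K\le GG''$.

If $G$ stayed bounded as $\zeta\downarrow0$, Gronwall's inequality would bound $G''$, and (2.4) would continue $G$ across $0$. This contradicts Pringsheim's theorem. Hence $G\uparrow\infty$.

Use $\log G$ as time, and put $\alpha=-G^2/G'>0$ and $\beta=K/G'^2>0$. Then
$$\dot\alpha=\alpha(\tfrac32-\beta),\qquad\dot\beta=\beta(\alpha-2\beta-1).$$
The proper function $\alpha-4\log\alpha+\beta-\frac32\log\beta$ has derivative $-2(\beta-\frac32)^2$. By LaSalle's principle, $(\alpha,\beta)\to(4,\frac32)$. Since $(1/G)'=1/\alpha$ and $GG''=(\beta+\frac12)G'^2$, the three limits follow.

The functions $\lambda G(\lambda\zeta)$ solve (2.4), and their Cauchy data at $\zeta=1$ tend to those of $4/\zeta$ as $\lambda\downarrow0$. Continuous dependence along arcs continues $G$ to all small $\zeta\ne0$ with $|\arg\zeta|\le2$.

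It remains to continue $G$ across $i\theta$ for $\theta\notin2\pi\mathbb Z$. From $K'=-GK$,
$$\frac{|K(x+i\theta)|}{K(x)}=\exp\Big(-\int_x^\infty\big[G(x')-\operatorname{Re}G(x'+i\theta)\big]dx'\Big).$$
The integrand is positive, so the ratio decreases to some $c<1$ as $x\downarrow0$. Integrating $K$ three times gives $\limsup|G(x+i\theta)|/G(x)\le c$. Since $G(x)\sim4/x$, the integral then diverges, so $c=0$.

Thus $G(x+i\theta)=o(1/x)$, and $K'=-GK$ gives $K(x+i\theta)=O(x^{-1/2})$. So $G,G',G''$ have limits at $i\theta$, and (2.4) continues $G$ there. Periodicity and compactness finish the proof. ∎

Write $m(X,z)=m_0(X-\kappa e_1,z)$. For $z\in\mathbb R$ define the **model**
$$v^z=\tfrac12XG'(\zeta),\qquad w^z=-G(\zeta)+v^z\cdot\nabla\log m,\qquad e^{-\zeta}=m(X,z)e^{-y}.\tag{2.5}$$
By (2.3) and (2.4), it solves (2.2). The series for $G$ shows that it is holomorphic at the zeros of $m$ too.

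## 3. Sideways continuation

Let $\mathbf x=(X,t)\in\mathbb C^3$. Consider a system
$$\partial_sY=\mathcal F(s,\mathbf x,Y,\partial_{\mathbf x}Y)+\mathcal E(s,\mathbf x,Y,\partial_{\mathbf x}Y),\tag{3.1}$$
where $\mathcal F$ and $\mathcal E$ are polynomials of fixed degree in $(Y,\partial_{\mathbf x}Y)$ with holomorphic coefficients. Assume a splitting $Y=(Y^1,Y^2)$ in which $\mathcal F^1$ contains no derivatives and $\mathcal F^2$ contains derivatives of $Y^1$ only.

Let $Y_*$ solve the system with $\mathcal E=0$. On the sets below, suppose that $M$ bounds $Y_*$, $\partial_{\mathbf x}Y_*$ and the coefficients of $\mathcal F$. Suppose that $d$ bounds the coefficients of $\mathcal E$ and the initial difference $(Y-Y_*)|_{s=s_0}$.

**Lemma 2.**

(a) Let the bounds hold for $|s-s_0|<\sqrt\tau$ and $|\mathbf x-\mathbf x_0|<\tau$, with $d\le\tau^2\le1$. Then $Y$ is holomorphic for $|s-s_0|<2c_0\sqrt\tau$ and $|\mathbf x-\mathbf x_0|<c_0\tau$, and there $|Y-Y_*|\le C\tau^{-1/2}d$. The constants $c_0$ and $C$ depend only on $M$.

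(b) Let the bounds hold on the $\sigma$-neighbourhood of a segment $[s_0,s_1]\times\{\mathbf x_0\}$. If $d\le d_0$, then $Y$ continues to a fixed neighbourhood of the segment, with $|Y-Y_*|\le Cd$. The neighbourhood, $d_0$ and $C$ depend only on $M$, $\sigma$ and $|s_1-s_0|$.

*Proof.* For (a), substitute
$$s=s_0+\sqrt\tau\,s',\qquad \mathbf x=\mathbf x_0+\tau\mathbf x',\qquad Y-Y_*=d\,(Z^1,\tau^{-1/2}Z^2).$$
By the structure of $\mathcal F$, the system for $Z$ has coefficients and data bounded in terms of $M$ alone. The Cauchy–Kovalevskaya theorem, proved by majorants, gives (a).

For (b), apply (a) $O(\tau^{-1/2})$ times. The total loss of radius in $\mathbf x$ is $O(\sqrt\tau)$, which is less than $\sigma/4$ for a suitable fixed $\tau$. The local solutions agree by uniqueness. ∎

**Corollary 3.** Consider solutions of (2.1) with $\varepsilon\to0$. Suppose that, uniformly near $(X_0,y_0,t_0)$, $\varepsilon p\to0$ and $(v,w)$ converges to a solution of (2.2). If the limit is holomorphic near $\{X_0\}\times[y_0,y_1]\times\{t_0\}$, then the solutions eventually continue to a fixed neighbourhood of this segment, with the same convergence.

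*Proof.* Put $\omega=v_y$, $A=\varepsilon\nabla v$, $B=\varepsilon^2\nabla w$ and $P=\varepsilon p$. Then
$$v_y=\omega,\qquad w_y=-\operatorname{div}v,\qquad\omega_y=-v_t+v\cdot\nabla v+w\omega+\varepsilon(\nabla P+\operatorname{div}A),$$
$$A_y=\varepsilon\nabla\omega,\qquad B_y=-\varepsilon\nabla\operatorname{tr}A,$$
$$P_y=\varepsilon(-w_t+v\cdot\nabla w-w\operatorname{div}v+\operatorname{div}\omega+\operatorname{div}B).$$
Apply Lemma 2(b) with $Y^1=v$. ∎

## 4. The solution far from the pole

Shift time so that the datum is prescribed at $t=-\ell$, where $2\Lambda_1e^{-\ell}=e^{-1/\varepsilon}$. In the periodic case, use the torus of side $2\pi\lceil\varepsilon^{-2}\rceil$, periodize $a$, and replace $b$ by the constant $2ie_3$. Fourier integrals are then sums. Rescaling gives the standard torus.

For a large constant $H$ and $\tau\ge-\ell$, put $\tau_1=\min(1,\tau+\ell)$ and
$$\mathcal C(\tau)=\{\eta\in\mathbb R^3:\ |\eta_h|\le3\tau_1/\varepsilon,\ |\eta_3-(\tau+H)_+|\le\tau_1\}.$$
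Define the tube
$$\mathcal T=\{(x,t):\ |\arg(t+\ell)|\le\pi/4,\ \operatorname{Re}t\le3,\ \operatorname{Im}x\in\mathcal C(\operatorname{Re}t)\}.$$
It contains real space for $-\ell\le t\le-H+\frac12$. For small $\varepsilon$, it also contains any given compact subset of
$$\mathcal T_0=\{|\operatorname{Im}X|<3,\ |\operatorname{Re}y-H|<1,\ -H<\operatorname{Re}t<3\}.$$

**Lemma 4.** There is $H\ge4$ such that, for small $\varepsilon$, there are $R_\varepsilon\ge\varepsilon^{-2}$ and $\eta_\varepsilon>0$ with the following properties. If $R\ge R_\varepsilon$ and $\|u_0-u_*\|_{H^2}<\eta_\varepsilon$, then (NS) has a solution on $\mathcal T$ with datum $u_0$. It is holomorphic in the interior, and $|v|+|w|+|p|\le C$ uniformly in $\varepsilon$.

Take any sequence of such solutions with $\varepsilon\to0$, and translate them by points $x^\varepsilon\in\mathbb R^2\times2\pi\mathbb Z$. Along a subsequence, $(v,w)$ converges locally uniformly on $\mathcal T_0$:

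- to the model $(v^z,w^z)$ translated by $X_0$, if $\varepsilon x^\varepsilon\to(X_0,z)$;
- to a constant $(0,w_0)$, if $\varepsilon x^\varepsilon\to\infty$.

On the torus, $x^\varepsilon$ is taken in the centred fundamental domain.

*Proof.* **The packet.** Write the solution with datum $2ie_3+a$ as $2ie_3+\Pi$. Here $\Pi=\sum_ne^{nt}\Pi_n$ is the Picard series, with $\Pi_n$ of degree $n$ in $a$. The spectrum of $\Pi_n$ lies in $|k-ne_3|\le n\varepsilon/10$.

The linear part of the equation for $\hat\Pi_n$ has multiplier $1-n-|k-e_3|^2$. This lies in $[-\varepsilon^2,0]$ for $n=1$, and is at most $-n^2/4$ for $n\ge2$. Incompressibility gives $|\hat\Pi_{j,3}|\le\varepsilon|\hat\Pi_j|/5$. Hence, for $k$ in the $n$-th spectral ball,
$$|k\cdot\hat\Pi_j(k')|\le n\varepsilon|\hat\Pi_j(k')|.\tag{4.1}$$

Let $M_n(k)=\varepsilon\sup|\hat\Pi_n(k,t)|$, with the supremum over the whole sector $|\arg(t+\ell)|\le\pi/4$. Duhamel's formula along rays gives
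$$M_n\le\frac Cn\sum_{j=1}^{n-1}M_j*M_{n-j}.$$
Since $\|M_1\|_{L^1}\le C$, we get $\|M_n\|_{L^1}\le C^n$ uniformly in $\varepsilon$.

Let $\varrho(k,\tau)=\max_{\eta\in\mathcal C(\tau)}(-k\cdot\eta)$ and $|g|_t=\int e^{\varrho(k,\operatorname{Re}t)}|\hat g|\,dk$. This norm is submultiplicative and bounds $g$ on the time-$t$ slice of $\mathcal T$. On the $n$-th spectral ball, $n\tau+\varrho(k,\tau)\le-n(H-2)$. Fix $H$ so large that the series for $\Pi$ converges geometrically in this norm.

Then $\varepsilon\Pi_h$ and the third component of $\Pi$ are $O(1)$. By (4.1), so is the pressure of $\Pi$.

**Its limit.** The functions $e^{-inx_3}(-\varepsilon\Pi_{n,h},i\Pi_{n,3})$ are bounded by $C^n$ for real $x$, have spectrum in $|k|\le n\varepsilon/10$, and are holomorphic in $|t|<\ell/2$. Along a subsequence, their translates converge locally uniformly in $(X,x_3,t)$. The limits $(v_n,w_n)$ are independent of $x_3$, and by Liouville's theorem they are independent of $t$.

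The sum $(0,-1)+\sum e^{-ny}(v_n,w_n)$ solves (2.2), so
$$nw_n=\operatorname{div}v_n,\qquad n(n-1)v_n=\sum_{j+l=n}(v_j\cdot\nabla v_l-l\,w_jv_l).$$
It is therefore determined by $v_1$. Since $\ell\varepsilon^2\to0$, the formula for $a$ shows that $v_1$ is the translate of $-2\Lambda_1Xm(X,z)$ in the first case, and is zero in the second. The limit is accordingly the model or $(0,-1)$.

**The perturbation.** Fix $\varepsilon$ and write $u=\bar u+e$ with $\bar u=b+\Pi$. Put $b'=b-2ie_3$. In the original variables, with $\mathbb P$ the Leray projector,
$$e_t-\Delta e+\mathbb P\operatorname{div}(e\otimes\bar u+\bar u\otimes e+e\otimes e)=\Delta b-\mathbb P\operatorname{div}(b\otimes b+b'\otimes\Pi+\Pi\otimes b').$$
On the torus the right side vanishes. On $\mathbb R^3$, $\hat b$ is an approximate identity of mass $2ie_3$ as $R\to\infty$. Each $\hat\Pi_n$ is continuous and compactly supported, and the series converges geometrically. So both $b'\otimes\Pi$ and the right side tend to zero in $\sup_t|\cdot|_t$.

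Since $|\partial_\tau\varrho|\le C_\varepsilon|k|$, for $t'$ on the segment $[-\ell,t]$ we have
$$|e^{(t-t')\Delta}\nabla^jg|_t\le C_\varepsilon|t-t'|^{-j/2}|g|_{t'}\qquad(j=0,1).$$
Use the norm $\sup_te^{-N|t+\ell|}|e|_t$, with $N=N(\varepsilon)$ so large that the linear Duhamel term has norm at most $\frac12$. For large $R$ and small $\eta_\varepsilon$, contraction gives a holomorphic $e$ with $\sup_t|e|_t\le\varepsilon^2$.

The pressure remains $O(1)$. The translates of $b$ converge along a subsequence to a constant, which is $2ie_3$ in the first case. The lemma follows. ∎

## 5. Stability of the pole

### 5.1. Logarithmic variables

Given $\varphi$, use (2.3) and put $s=-\log r$. In this section a prime denotes $\partial_s$. Define
$$V=r^2v,\qquad W=r\tilde w,\qquad A=r^{1/2}\nabla V,\qquad B=r\nabla W,\qquad P=\varepsilon r^{7/2}p,$$
with $\nabla$ taken at fixed $r$. Write $Y=Y[\varphi]=(V,V',W,A,B,P)$ and $\Omega_0=\{|X|<2,\ |t|<2\}\subset\mathbb C^3$.

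**Proposition 5.** Given $M_0$, the following holds for all small $\delta$, all $\varepsilon\le\delta$ and all $\lambda\le\delta^4$. Let $\varphi_0$ be holomorphic with $\|\varphi_0\|_{C^{20}(\Omega_0)}\le M_0$. Suppose that a solution of (2.1) is holomorphic near the graph $y=\varphi_0+\lambda$ over $\Omega_0$, and that on this graph
$$|Y[\varphi_0]-(-2X,0,-4,0,0,0)|\le\delta/2.$$
Then there are holomorphic functions $\varphi$ and $U$ on $\{|X|,|t|<\frac23\}$ with
$$|\varphi-\varphi_0|\le\lambda\delta^{1/2},\qquad|U+2X|\le\delta^{1/2}.$$
The solution continues to $y=\varphi+r$ for $0<|r|\le\lambda$ and $|\arg r|\le2$, and there
$$|r^2v-U|+|r\tilde w-\operatorname{div}U|\le C_{\lambda,\delta}|r|^{1/7}.$$

The proof occupies this section. We first derive the system for $Y$. Put
$$g=\nabla\varphi,\qquad\nu=1-\varepsilon^2g\cdot g,\qquad\Gamma(v,v)=-\varepsilon^2\nu^{-1}g\,\nabla^2\varphi(v,v).$$
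Then $\mathcal L=v\cdot\nabla+\tilde w\partial_r-\nu\partial_r^2+\mathcal R$, where
$$\mathcal R=-\partial_t+(\varphi_t-\varepsilon^2\Delta\varphi)\partial_r-2\varepsilon^2g\cdot\nabla\partial_r+\varepsilon^2\Delta.$$
Substitute $w=\tilde w+g\cdot v$ and $\mathcal Lv=-\varepsilon^2(\nabla p-gp_r)$ into $p_r=\mathcal Lw$. This gives
$$\nu p_r=\nabla^2\varphi(v,v)+Q,\qquad Q=\mathcal L\tilde w+[\mathcal R,g\cdot{}]v-\varepsilon^2g\cdot\nabla p,$$
$$\nu v_{rr}=v\cdot\nabla v+\Gamma(v,v)+\tilde wv_r+\mathcal Rv+\varepsilon^2\nabla p-\varepsilon^2\nu^{-1}gQ.$$

Now use $\tilde w_r=-\operatorname{div}v$, $v_r=-r^{-3}(V'+2V)$, and
$$r^4\nabla^2v=r^{3/2}\nabla A,\qquad r^4\Delta\tilde w=r^2\operatorname{div}B,\qquad\varepsilon r^4\nabla p=r^{1/2}\nabla P.$$
These show that $r^4Q$, $r^4\mathcal Rv$ and $\varepsilon r^4\nabla p$ are polynomials in $(Y,\partial_{\mathbf x}Y)$ with coefficients $O(|r|^{1/2})$. Up to errors $\mathcal E$ of this kind, $Y$ therefore solves
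$$\begin{gathered}\nu(V''+5V'+6V)=V\cdot\nabla V+\Gamma(V,V)-W(V'+2V),\qquad W'+W=\operatorname{div}V,\\ A'=-\tfrac12A,\qquad B'=-2B,\qquad P'=-\tfrac72P.\end{gathered}\tag{5.1}$$
The errors in the last three equations are, respectively,
$$r^{1/2}\nabla V',\qquad r^{1/2}\nabla\operatorname{tr}A,\qquad-\varepsilon r^{1/2}\nu^{-1}\big(\nabla^2\varphi(V,V)+r^4Q\big).$$
This is a system of the form (3.1), with $Y^1=V$.

### 5.2. Stationary solutions

A **frame** $(\Omega,\varphi,c)$ consists of:

- an open set $\Omega\subset\Omega_0$ over a disc in $t$, whose slices $\Omega_t$ are convex and contain $\{|X|<\frac34\}$;
- a holomorphic $\varphi$ with $\|\varphi\|_{C^{20}(\Omega)}<M_0+2$;
- a holomorphic centre $c(t)\in\mathbb C^2$ with $\|c\|_{C^{20}}<\frac18$.

**Lemma 6.** For small $\varepsilon$, each frame determines holomorphic maps $U,\xi:\Omega\to\mathbb C^2$ such that
$$6\nu U=U\cdot\nabla U+\Gamma(U,U)-2(\operatorname{div}U)U,\qquad U\cdot\nabla\xi=-2\nu\xi.\tag{5.2}$$
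They satisfy $U=-2(X-c)+O(\varepsilon^2)$ and $\xi=X-c+O(\varepsilon^2)$ in $C^{10}(\Omega)$. They depend holomorphically on $(\varphi,c)$ and are compatible with restriction of $\Omega$.

*Proof.* Fix $t$. Solve $\ddot\gamma+\Gamma(\dot\gamma,\dot\gamma)=0$ with $\gamma(0)=c$ and $\gamma(1)=X$ by contraction among curves with $|\dot\gamma-(X-c)|\le\frac14$. These curves stay in $\Omega_t$ by convexity. The solution $\gamma_X$ differs from the segment by $O(\varepsilon^2)$, together with 16 derivatives in $(X,t)$.

Put $E(X)=\dot\gamma_X(1)$ and $\alpha(X)=\dot\gamma_X(0)$. Uniqueness gives $E(\gamma_X(\tau))=\tau\dot\gamma_X(\tau)$ and $\alpha(\gamma_X(\tau))=\tau\alpha(X)$. Hence
$$E\cdot\nabla E+\Gamma(E,E)=E,\qquad E\cdot\nabla\alpha=\alpha,\qquad\operatorname{div}E(c)=2.$$
The operator $I_kh(X)=\int_0^1h(\gamma_X(\tau))\tau^{k-1}d\tau$ satisfies $(E\cdot\nabla+k)I_kh=h$. For $k=0$ we require $h(c)=0$. Set
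$$J=\exp I_0(\operatorname{div}E-2),\qquad\beta=-6J^{-2}I_3(\nu J^2),$$
$$U=\beta E,\qquad\xi=\alpha\exp I_0(-2\nu/\beta-1).$$
The last expression is defined because $\beta(c)=-2\nu(c)$.

We have $E\cdot\nabla\beta+(2\operatorname{div}E-1)\beta=-6\nu$, which is the first equation of (5.2). The second equation and the remaining assertions follow from the formulas. ∎

Thus $Y_*=(U,0,\operatorname{div}U,0,0,0)$ is a stationary solution of (5.1).

Our frames will satisfy the stronger bounds $\|\varphi\|_{C^{20}}\le M_0+1$ and $\|c\|_{C^{20}}\le\frac1{16}$. Cauchy estimates in $(\varphi,c)$ then apply. In particular, $\partial_cU=2I+O(\varepsilon^2)$.

Define
$$D(\rho)=\{(X,t)\in\Omega:\ |\xi|<\rho,\ |t|<\rho\}.$$
Suppose $1\le\rho\le\frac32$ and $D(\rho)\Subset\Omega$. Since $\xi$ is $C^2$-close to a translation, the slices of $D(\rho)$ are convex, and $\xi$ maps each biholomorphically onto the ball of radius $\rho$. Also, $D(\rho)$ contains the $\tau/3$-neighbourhood of $D(\rho-\tau)$.

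### 5.3. Linear stability

Let $L$ be the linearization of (5.1) at $Y_*$. For $\psi(X,t)\in\mathbb C$ and $\chi(t)\in\mathbb C^2$, put
$$\mathcal K(\psi,\chi)=\big(2\psi U+\partial_cU\chi,\ 2\psi U,\ \operatorname{div}(\psi U+\partial_cU\chi),\ 0,0,0\big).$$
These modes move the pole and the centre. Substitution, using (5.2) and its $c$-derivative, gives
$$L\mathcal K(\psi,\chi)=\mathcal K(\psi,0).\tag{5.3}$$
All other modes decay.

**Lemma 7.** Let $Z$ be holomorphic with $|Z|\le1$ on $D(\rho)$. For $s\ge0$ and $0<\tau<\frac14$, there are holomorphic $\psi,\chi$ such that on $D(\rho-\tau)$,
$$|e^{sL}Z-\mathcal K(\psi,\chi)|\le C\tau^{-2}e^{-s/3},\qquad|e^{sL}Z|+|\psi|+|\chi|\le C\tau^{-2}e^{2s}.$$

*Proof.* The components $A,B,P$ decouple and decay, so we omit them. The variable $t$ is a holomorphic parameter.

Use $\xi$ as the coordinate. Let $F$ be the perturbation of $V$, written in the basis $\partial_\xi$, and let $S$ be the perturbation of $W$. Put $N=\xi\cdot\nabla_\xi$. By (5.2), $\nu^{-1}U\cdot\nabla=-2N$ exactly. Thus $L=L_0+L_1$, where $L_0$ is the system
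$$F''+F'+2NF=4S\xi,\qquad S'+S=\operatorname{div}_\xi F.\tag{5.4}$$
The operator $L_1$ adds to these two equations terms in $F,F',S$ without $\xi$-derivatives. Their coefficients are $O(\varepsilon^2)$ in $C^6$.

On the ball of radius $\rho-\tau$, let $\|h\|=\sum_n\sup|h_n|$, where $h_n$ is the homogeneous part of degree $n$. This norm is submultiplicative, and $\sup|h|\le\|h\|\le C\|h\|_{C^2}$. Let $\mathcal B$ be the space with norm
$$\|(1+N)^{1/2}F\|+\|F'\|+\|S\|.$$
Then $\|L_1\|_{\mathcal B\to\mathcal B}=O(\varepsilon^2)$ and $\|Z\|_{\mathcal B}\le C\tau^{-2}$.

Give $(\psi,\chi)$ the norm $\|(1+N)\psi\|+|\chi|$. As a map into $\mathcal B$, $\mathcal K$ differs by $O(\varepsilon^2)$ from
$$\mathcal K_0(\psi,\chi)=(-4\psi\xi+2\chi,\ -4\psi\xi,\ -2(N+2)\psi).$$

System (5.4) splits into blocks in which $F$ has degree $n$ and $S$ has degree $n-1$. The block $n=0$ consists of the modes $\mathcal K_0(0,\chi)$ and of modes proportional to $e^{-s}$.

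For $n\ge1$, put
$$\Theta=\operatorname{div}F'+2\operatorname{div}F+(2n+2)S=S''+3S'+(2n+4)S.$$
From (5.4) and $\operatorname{div}(S\xi)=(n+1)S$ we get $\Theta'=\Theta$. On $\mathcal K_0(\psi,0)$, with $\psi$ of degree $n-1$, we have $\Theta=-4(n+1)(n+4)\psi$. Since $\|\operatorname{div}F\|\le Cn\|F\|$, the projection onto these modes along $\{\Theta=0\}$ is bounded uniformly in $n$.

Now take data of norm one with $\Theta=0$. Then $\|S(0)\|\le1$ and $\|S'(0)\|\le C\sqrt n$. The equation $\Theta=0$ gives $\|S(s)\|\le Ce^{-3s/2}$. The first equation of (5.4) then gives $\sqrt n\|F\|+\|F'\|\le Ce^{-s/2}$.

Summing over the blocks,
$$\mathcal B=\operatorname{ran}\mathcal K_0\oplus\mathcal B_-,\qquad\|e^{sL_0}\|\le Ce^s,\qquad\|e^{sL_0}|_{\mathcal B_-}\|\le Ce^{-s/2}.$$
For small $\varepsilon$, it follows that $\|e^{sL}\|\le Ce^{2s}$, that $\mathcal K$ is bounded below, and that $\mathcal B=\operatorname{ran}\mathcal K\oplus\mathcal B_-$. The corresponding projection $\mathcal Q$ onto $\mathcal B_-$ is uniformly bounded.

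By (5.3), $\operatorname{ran}\mathcal K$ is invariant under $L$. Hence $\mathcal Qe^{sL}=e^{s(L_0+\mathcal QL_1)}\mathcal Q$, where the semigroup on the right acts on $\mathcal B_-$. It is a small bounded perturbation of $e^{sL_0}$, so its norm is at most $Ce^{-s/3}$. ∎

For $n=1$, the equation $\Theta=0$ has exponents $(-3\pm i\sqrt{15})/2$. These match the $n^{-3/2}$ error term for (1.1) in [L].

### 5.4. Proof of Proposition 5

We iterate the following statement about a frame and parameters $(\theta,\lambda,\rho)$:
$$D(\rho)\Subset\Omega,\qquad\lambda\le\theta^{40},\qquad|Y[\varphi]-Y_*|\le\theta^{10}\ \text{ on }D(\rho)\text{ at }r=\lambda.\tag{5.5}$$
It holds initially for the frame $(\Omega_0,\varphi_0,0)$, with $\theta=\delta^{1/10}$ and $\rho=\frac32$.

Put $\sigma=1/|\log\theta|$. We shall obtain (5.5) for a new frame, with
$$\theta^+=\theta^{41/40},\qquad\lambda^+=\theta\lambda,\qquad\rho^+=\rho-4\sigma.$$
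In Steps 1 and 2, $\lesssim$ and $O(\cdot)$ allow a constant times a fixed power of $|\log\theta|$.

**Step 1: evolution.** Let $s_0=-\log\lambda$, $s_*=-\log\lambda^+$ and $Z=Y-Y_*$. Put $\tau=\sigma^6$ and $h=c_0\sqrt{\tau/3}$. Divide $[s_0,s_*]$ by points $s_k$ into $O(1)\cdot\sigma^{-4}$ intervals of length at most $h$, where this $O(1)$ is a constant. We claim that
$$|Z(s_k)|\le\theta^7\quad\text{on }D(\rho-3k\tau).$$

Suppose this holds up to index $k$. Lemma 2(a) continues $Z$ to $|s-s_k|<2h$ over $D(\rho-(3k+1)\tau)$, with $|Z|\lesssim\theta^7$. The coefficients of $\mathcal E$ are $O(\theta^{20})$. Cauchy estimates therefore give
$$|Z'-LZ|\lesssim\theta^{14}\quad\text{on }[s_0,s_{k+1}]\times D(\rho-(3k+2)\tau).$$
Apply Duhamel's formula starting from $s_0$, together with Lemma 7. Since $e^{2(s_*-s_0)}=\theta^{-2}$,
$$|Z(s_{k+1})-e^{(s_{k+1}-s_0)L}Z(s_0)|\lesssim\theta^{12}\quad\text{on }D(\rho-3(k+1)\tau).$$
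Thus $|Z(s_{k+1})|\lesssim\theta^8$, with constants independent of $k$. This proves the claim for small $\theta$.

The total loss of radius is at most $C\sigma^2<\sigma$. Lemma 7 now gives, on $D(\rho-\sigma)$,
$$Z(s_*)=\mathcal K(\psi,\chi)+O(\theta^{31/3}),\qquad|\psi|+|\chi|\lesssim\theta^8.\tag{5.6}$$

**Step 2: recentring.** Take the new frame
$$\Omega^+=D(\rho-2\sigma),\qquad\varphi^+=\varphi+\lambda^+\psi,\qquad c^+=c+\chi.$$
On $\Omega^+$, $\psi$ and $\chi$ are $O(\theta^8)$ in $C^{20}$. Lemma 6 and Cauchy estimates give
$$Y_*^+=Y_*+\mathcal K(0,\chi)+O(\theta^{16}),\qquad\xi^+-\xi=O(\theta^8).$$
In particular, $D^+(\rho^+)\subset D(\rho-3\sigma)\Subset\Omega^+$.

For $|s^+-s_*|<h/2$, put $\omega=\psi e^{s^+-s_*}$. Then $r=(1+\omega)r^+$, and the change of variables is exactly
$$V^+=\frac V{(1+\omega)^2},\qquad W^+=\frac W{1+\omega}-\frac{V\cdot\nabla\omega}{(1+\omega)^2},\qquad P^+=\frac P{(1+\omega)^{7/2}}.\tag{5.7}$$
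The right sides are evaluated at $s=s^+-\log(1+\omega)$. This lies in the domain from Step 1, because $|\omega|\lesssim\theta^8$ is much smaller than $h$. Expanding,
$$V^+=V(s^+)-2\omega U+O(\theta^{15}),\qquad W^+=W(s^+)-\operatorname{div}(\omega U)+O(\theta^{15}).$$
The first identity may be differentiated in $s^+$. Hence the first three components of $Y^+(s_*)$ equal those of $Y(s_*)-\mathcal K(\psi,0)$, up to $O(\theta^{15})$. Also $A^+,B^+=O(\theta^{20})$ by definition, and $P^+=O(\theta^{31/3})$.

By (5.6), $|Y^+-Y_*^+|\lesssim\theta^{31/3}$ on $D(\rho-3\sigma)$ at $r^+=\lambda^+$. Since $31/3>41/4$, this is at most $(\theta^+)^{10}$. So (5.5) is reproduced.

**Step 3: the limit.** Index the iterates by $n$. The numbers $\sigma_n$ decrease geometrically, and the $\theta_n$ decrease faster. For small $\delta$, the radii therefore stay above $1$ and the stronger frame bounds persist.

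The frames converge on $\{|X|<\frac34,\ |t|<1\}$. Call the limits $\varphi$, $U$ and $Y_*$. Then
$$|\varphi-\varphi_n|\le\lambda_{n+1}\theta_n^7,\qquad|Y_*-Y_{*,n}|\le\theta_n^7,$$
and the same bounds hold for first derivatives. This gives the stated bounds on $\varphi$ and $U$.

For real $r\in[\lambda_{n+1},\lambda_n]$, apply (5.7) with $\omega=(\varphi-\varphi_n)/r$ to the solution from Step 1. On $\{|X|,|t|<0.7\}$ we obtain
$$|Y[\varphi]-Y_*|\le\theta_n^6\le C_{\lambda,\delta}\,r^{1/7}.$$
The last inequality uses $\lambda_{n+1}=\lambda_0\theta_0^{-40}\theta_n^{41}$ and $6/41>1/7$.

Finally, apply Lemma 2(b) on the segments $[s,s\pm2i]$. Its smallness condition holds for every $r\le\lambda_0$, because $\theta_0$ is small. This extends the solution and the estimate to $|\arg r|\le2$. ∎

## 6. Proofs of Theorems 1 and 3

Take $u_0$ in the $H^2$-ball of Lemma 4. For $|X|\le\frac52$ and $|z|\le1$ we have $|m-1|<1$, so $\log m$ is holomorphic there. This fixes $M_0$.

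We choose $\delta$ small, then $\lambda\le\min(\delta^4,\eta_0)$ small, and finally $\varepsilon$ small.

Consider points with $x_h$ and $t$ real, $-H+\frac14\le t\le\frac12$, and $-\lambda/10\le\operatorname{Re}y\le H$. Real space corresponds to $\operatorname{Re}y=-t$. Call such a point **inner** if
$$m(X,\varepsilon\operatorname{Re}x_3)e^{-y}=e^{-\zeta}\quad\text{for some }|\zeta|<\lambda/2,$$
and **outer** otherwise.

### Outer points

Join an outer point to $\operatorname{Re}y=H$ by a horizontal segment in the $y$-plane. Since $|m|\le1$ at real points, $\operatorname{Re}\zeta\ge-\lambda/10$ on this segment. By Lemma 1, the corresponding values of $e^{-\zeta}$ stay in a fixed compact set on which the model is holomorphic.

Along any sequence of solutions and outer points with $\varepsilon\to0$, Lemma 4 and Corollary 3 apply to a subsequence. Arguing by contradiction, we conclude that for small $\varepsilon$ the solution continues along all these segments. Moreover, $(v,w,\varepsilon p)$ is uniformly bounded on complex neighbourhoods of fixed size of the segments.

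### Inner points

At an inner point $|m|\ge e^{-\lambda}$. Since $\hat m_0\ge0$, the function $|m_0|$ has a unique, nondegenerate maximum at $0$. So $X-\kappa e_1=O(\sqrt\lambda)$, and $\operatorname{Re}x_3$ is within $\lambda/2$ of $2\pi j$ for some $j$ in the finite set $\mathcal J=\{j:|\varepsilon j|\le C\sqrt\lambda\}$.

For $j\in\mathcal J$, take
$$\varphi_{0,j}=\log m(X,2\pi\varepsilon j)-2\pi ij.$$
The additive constant is removed by translating $x_3$. By Lemma 1, the model's value of $Y[\varphi_{0,j}]$ at $r=\lambda$, with $P=0$, tends to $(-2X,0,-4,0,0,0)$ as $\lambda\to0$.

The graph $r=\lambda$ is reached from $\mathcal T_0$ within $\operatorname{Re}\zeta\ge\lambda$. Lemma 4 and Corollary 3 therefore verify the hypothesis of Proposition 5, uniformly in $j$. We obtain functions $\varphi_j$ and $U_j$.

Put $r=y-\varphi_j$. Near the inner points $r=\zeta+O(\varepsilon+\lambda\delta^{1/2})$, so inner points have $|r|<\lambda$. For fixed $(X,t)$, the inner and outer continuations agree near $r=\lambda$. Hence they agree on the connected set $\{\frac34\lambda\le|r|\le\lambda,\ \operatorname{Re}r\ge0\}$.

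In the original variables, Proposition 5 gives
$$u=\frac{\mathcal A_j+O(|r|^{1/7})}{r^2},\qquad\mathcal A_j=-\big(\varepsilon^{-1}U_j,\ iU_j\cdot\nabla\varphi_j\big).\tag{6.1}$$
By Cauchy estimates, (6.1) can be differentiated in $\operatorname{Re}r\ge0$, losing a factor $|r|^{-1}$.

### First contact with real space

For real $|X|\le\frac12$, $\log m(X,z)$ is uniformly strictly concave, with its maximum at $\kappa e_1$. So for real $|t|\le\frac12$, $\operatorname{Re}\varphi_j(\cdot,t)$ has a unique nondegenerate maximum $\mu_j(t)$, attained at a point $X_j(t)$ near $\kappa e_1$. Also $|\mu_j'|\le\frac12$.

Put $\mu=\max_j\mu_j$, so that $|\mu|\le\lambda\delta^{1/2}$. We have continued the solution to $\mu(t)<\operatorname{Re}y\le H$. On the slice $\operatorname{Re}y=\mu_j(t)+d$,
$$\operatorname{Re}r\asymp d+|X-X_j(t)|^2.\tag{6.2}$$

Let $T$ be the unique zero of the increasing function $t+\mu(t)$. The continuation is analytic on real space for $-\ell<t<T$, and bounded up to any earlier time. For $t\le-H$ it is the $H^2$ solution, by uniqueness of mild solutions with $\hat u\in L^\infty_tL^1_k$. By analyticity and the continuation criterion, it is that solution for all $t<T$.

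At time $T$, $r$ vanishes at exactly one real point for each $j$ with $\mu_j(T)=-T$. These points form $\Sigma$. Since $\nabla U_j$ is close to $-2I$, (6.1) and (6.2) show that $u$ is unbounded near each of them. It is bounded elsewhere. For these $j$, real space has $d=-t-\mu_j(t)\asymp T-t$. This proves blow-up and statements 1 and 2.

### Rates

On $\mathbb R^3$ we first control the far field. Let $\vartheta$ be a smooth cutoff that vanishes on a ball containing all inner points and equals $1$ outside a larger ball. Up to time $T$, $u$ and $\nabla u$ are bounded on $\operatorname{supp}\vartheta$, and $p$ and $\nabla p$ are bounded on $\operatorname{supp}\nabla\vartheta$.

Test (NS) and its first derivatives against $\vartheta^2$ times the conjugate of the differentiated unknown. The pressure terms are supported in $\operatorname{supp}\nabla\vartheta$. For $I=\int\vartheta^2(|u|^2+|\nabla u|^2)$ we get $I'\le C(1+I)$. Thus only neighbourhoods of $\Sigma$ contribute to the divergence of the norms.

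There, $\operatorname{Im}r$ can replace $x_3$ as a coordinate. By (6.2),
$$\int|X-X_j|^\alpha|r|^{-\beta}\,dx\asymp d^{\,2+\alpha/2-\beta}\qquad(\alpha\ge0,\ \beta>2+\alpha/2).\tag{6.3}$$

If $\kappa=\frac14$, then $U_j(X_j,t)$ is close to $-\frac12e_1$. So $|u|\asymp|r|^{-2}$ and $|\nabla u|\asymp|r|^{-3}$, and statement 3 follows.

In the symmetric case, every step commutes with $X\mapsto-X$. So $\varphi_j$ is even, $V$ is odd and $X_j=0$. Schwarz's lemma gives $V-U_j=O(|X||r|^{1/7})$. Using $|X|^2\le C|r|$, we find
$$|v|\asymp\frac{|X|}{|r|^2},\qquad|v_r|\asymp\frac{|X|}{|r|^3},\qquad|w|\le\frac C{|r|},\qquad|\nabla u|\le C\Big(\frac{|X|}{|r|^3}+\frac1{|r|^2}\Big).$$
Now (6.2) and (6.3) give statement 4.

Finally, the solution from $u_*$ stays in the $H^2$-ball for a short time $t_0$. The time-$t_0$ map is continuous from $H^1$ to $H^2$. The preimage of the ball is the required set $\mathcal O$. This proves Theorem 1. ∎

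### Proof of Theorem 3

Work on the torus with $\kappa=\frac14$. For large $h$, let $\mathbf u_0(x)=2\operatorname{Re}a(x+ihe_3)$ for real $x$. This is a small real trigonometric polynomial, so its solution $\mathbf u$, started at $t=-\ell$, is global.

The datum $u_0=2ie_3+\mathbf u_0(\cdot-ihe_3)$ equals $u_*+O(e^{-h})$, so the preceding analysis applies to its solution $u$. Complex Galilean invariance gives
$$\hat u(k,t)=e^{(h+2(t+\ell))k_3}\,\hat{\mathbf u}(k,t)\qquad(k\ne0)$$
for $t$ near $-\ell$. By analyticity in time, this holds for all $t<T$.

Fix $t\in(-\frac12,-\frac14)$. On the slice $\operatorname{Im}x_3=t+\mu(t)+d$, (6.1)–(6.3) give $\|u\|_2^2\asymp d^{-2}$. By Parseval's identity,
$$\sum_ke^{2(\sigma_*-d)k_3}|\hat{\mathbf u}(k,t)|^2\asymp d^{-2},\qquad\sigma_*=h+2\ell+t-\mu(t).$$
Since $\mathbf u$ is real, we may replace $k_3$ by $|k_3|$. Rescale to the standard torus. ∎

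## 7. Proof of Theorem 2

We use a standard consequence of pluripotential theory.

**Fact.** Let $h_n$ be plurisubharmonic functions, locally uniformly bounded above, on a connected open set in $\mathbb C^d$. If $h_n\to-\infty$ on a nonpluripolar set, then $h_n\to-\infty$ everywhere.

Indeed, otherwise the compactness theorem for subharmonic functions [H] shows that the upper regularization of $\limsup h_n$ is plurisubharmonic and not identically $-\infty$. It equals $\limsup h_n$ outside a pluripolar set [BT], which is a contradiction. Recall also that subsets of $\mathbb R^d$ of positive Lebesgue measure are nonpluripolar.

**Statement 1.** Let $\mathcal U=\{(u_0,t):0<t<T^*(u_0)\}$, with $u_0$ complex. This open set is connected, because one can first decrease $t$ and then move $u_0$ along a segment. Put
$$h_n(u_0,t)=\frac1n\log\max_{|\alpha|=n}\frac{|\partial_x^\alpha u(0,t)|}{\alpha!}.$$
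These functions are plurisubharmonic and locally uniformly bounded above on a complex-time neighbourhood of $\mathcal U$. The field $u(\cdot,t)$ is entire exactly when $h_n\to-\infty$.

By §6 with $\kappa=\frac14$, there is a nonempty open set $\mathcal N\subset\mathcal U$ on which $u(\cdot,t)$ is not entire. Indeed, at every shifted time in $(-\frac12,-\frac14)$, the continuation from real space becomes unbounded as $\operatorname{Re}y\downarrow\mu(t)$.

Suppose that the Borel set $\mathcal S$ of real pairs for which $u(\cdot,t)$ is entire has positive $\mathbb G\otimes dt$-measure. Choose $(u_1,t_1)\in\mathcal U$ such that every ball about it meets $\mathcal S$ in positive measure.

Let $E_d$ be the real span of the first $d$ eigenvectors of the covariance of $\mathbb G$. For large $d$, a polygonal path in $\mathcal U\cap((u_1+E_d+iE_d)\times\mathbb R)$ joins $(u_1,t_1)$ to $\mathcal N$. Small translates of this path also lie in $\mathcal U$ and end in $\mathcal N$.

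The measure $\mathbb G$ is the product of a nondegenerate Gaussian on $E_d$ and a measure on $E_d^\perp$. By Fubini's theorem, there is a real $u_2$ arbitrarily close to $u_1$ such that $\mathcal S$ has positive Lebesgue measure in $(u_2+E_d)\times\mathbb R$, within a small ball about $(u_1,t_1)$.

Apply the Fact in the complexification of this affine space. It gives $h_n\to-\infty$ along the translated path, and so at a point of $\mathcal N$. This is a contradiction.

Thus, for almost every $u_0$, there is a time at which $u$ is not entire. Apply the Fact again, in the variable $t$ alone. The times at which $u$ is entire form a polar set, which has Hausdorff dimension zero.

**Statement 2.** Fix $\tau>0$. Let $\mathcal P_n(u_0)$ be the $n$-homogeneous term of the Picard series in $C([0,\tau];H^1)$. Then $\|\mathcal P_n(u_0)\|\le C_\tau^n\|u_0\|_{H^1}^n$. So $h_n=\frac1n\log\|\mathcal P_n\|$ is plurisubharmonic and locally uniformly bounded above on the whole complex space of data.

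If $T^*(Au_0)>\tau$ for every $A\in\mathbb C$, the solution is entire in $A$, so $h_n(u_0)\to-\infty$. Conversely, if $h_n(u_0)\to-\infty$, the Picard series converges and $T^*(u_0)>\tau$.

Theorem 1 and scaling provide a nonempty open set on which $T^*<\tau$. On the standard torus, this uses that the rescaled lifespan is $O(\varepsilon^3)$. If $h_n\to-\infty$ on a set of positive $\mathbb G$-measure, the same slicing argument gives $h_n\to-\infty$ at a point of this open set. This is a contradiction. Taking $\tau=1,\frac12,\frac13,\dots$ completes the proof. ∎

## References

- [BF] A. Biswas, C. Foias, *On the maximal space analyticity radius for the 3D Navier–Stokes equations and energy cascades*, Ann. Mat. Pura Appl. 193 (2014).
- [BFM] C. Boldrighini, S. Frigio, P. Maponi, *On the blow-up of some complex solutions of the 3-d Navier–Stokes equations: theoretical predictions and computer simulations*, arXiv:1702.07139.
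- [BFPRT] C. Bardos, U. Frisch, W. Pauls, S. S. Ray, E. S. Titi, *Entire solutions of hydrodynamical equations with exponential dissipation*, Comm. Math. Phys. 293 (2010).
- [BT] E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).
- [CLNZ] K. Chen, H. Li, Q.-H. Nguyen, P. Zhang, *Failure of analyticity-radius growth in energy-canceling fluid models*, arXiv:2609.05023.
- [FT] C. Foias, R. Temam, *Gevrey class regularity for the solutions of the Navier–Stokes equations*, J. Funct. Anal. 87 (1989).
- [G] Y. Giga, *Time and spatial analyticity of solutions of the Navier–Stokes equations*, Comm. Partial Differential Equations 8 (1983).
- [H] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994, §3.2.
- [L] D. Li, *On a nonlinear recurrent relation*, arXiv preprint, 2009.
- [LR] Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.
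- [LS] D. Li, Ya. G. Sinai, *Blow ups of complex solutions of the 3D Navier–Stokes system and renormalization group method*, J. Eur. Math. Soc. 10 (2008), 267–313.
- [NGS] P. K. Newton, J. D. Gibbon, K. R. Sreenivasan, *Recent AI constructions of Navier–Stokes singularities viewed in the light of classical vortex dynamics*, arXiv:2612.09131.
- [O] OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, 2026.
- [PS] P. Poláčik, V. Šverák, *Zeros of complex caloric functions and singularities of complex viscous Burgers equation*, J. Reine Angew. Math. 616 (2008).
- [W] C. Y. Wang, *The three-dimensional flow due to a stretching flat surface*, Phys. Fluids 27 (1984).
- [WTC] J. Weiss, M. Tabor, G. Carnevale, *The Painlevé property for partial differential equations*, J. Math. Phys. 24 (1983).
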